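\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Ps}{Ps}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Z}{\mathbb{Z}}
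\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\Rps}{R^{\mathrm{ps}}}
\newcommand{\Rchi}{R^{\mathrm{ps},\chi}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hB}{\widehat{B}}

\begin{document}
\title{Dimension and connectedness of pseudodeformation rings of number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend Mazur's lower bound for the dimension of a global Galois deformation ring, and the connectedness theorem that accompanies it, to the pseudodeformation ring of an arbitrary semisimple residual representation. Outside the totally even case, we also show that this ring is Gorenstein whenever the bound is attained.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the irreducible components of universal pseudodeformation rings. Let $F$ be a number field, let $p$ be a prime, and let $S$ be a finite set of places of $F$ containing those above $p$ and $\infty$. Let $\cO$ be the ring of integers of a finite extension of $\Q_p$, with residue field $k$, and let $\rhobar : G_{F,S} \to \GL_n(k)$ be a direct sum of absolutely irreducible continuous representations. We write $\Rps$ for its universal pseudodeformation ring \cite{Che14}, and set
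\begin{equation}\label{eqn_e}
e = 2 + \sum_{v \mid \infty} \left( [F_v : \R]\, n^2 - \dim_k H^0(G_{F_v}, \ad \rhobar) \right).
\end{equation}
Thus $e \geq 2$, with equality exactly when $\rhobar$ is totally even: that is, when $F$ is totally real and every complex conjugation acts by a scalar.

If $\rhobar$ is irreducible then $\Rps$ is the deformation ring of Mazur, who showed in \cite{Maz89} that it has a presentation $\cO[[x_1, \dots, x_a]]/(f_1, \dots, f_b)$ with $1 + a - b = e$. It follows that every irreducible component has dimension at least $e$; that $\Rps$ is connected in dimension $e-1$, by Grothendieck's theorem \cite[XIII.2.1]{SGA2}; and that $\Rps$ is a complete intersection if its dimension is $e$, as the dimension conjecture \cite[Lecture 4]{Gou01} predicts. Connectedness statements of this kind are what allow one to carry modularity from one component to the next in \cite{SW99, Tho15, Pan22, DT26}.

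If $\rhobar$ is reducible then obstruction theory supplies no such presentation of $\Rps$, and it has been an open problem whether these consequences persist. We show that they do, provided that `complete intersection' is replaced by `Gorenstein'.

\begin{theorem}[Theorem \ref{thm_main}]\label{thm_intro}
Let $F$, $p$, $S$ and $\rhobar$ be as above.
\begin{enumerate}
\item Every irreducible component of $\Spec \Rps$ has dimension at least $e$.
\item If $\Spec \Rps$ is the union of two proper closed subsets, then their intersection has dimension at least $e-1$.
\item If $\rhobar$ is not totally even and $\dim \Rps = e$, then $\Rps$ is Gorenstein.
\end{enumerate}
\end{theorem}

There is a version with fixed determinant (Theorem \ref{thm_fixed_det}), in which the Leopoldt defect causes no loss. For example, if $p$ is odd, $F$ is totally real, and $\rhobar$ is totally odd of dimension 2, then all components of the fixed determinant ring have dimension at least $1 + 2[F:\Q]$, and the ring is connected in dimension $2[F:\Q]$. We do not prove the upper bound $\dim \Rps \leq e$, which for $n = 1$ is Leopoldt's conjecture, and we impose no local conditions at the places of $S$.

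To our knowledge, earlier results in this direction either take $n = 2$ or assume that $\rhobar$ is multiplicity free. For $n = 2$ and $F = \Q$ the dimension of the components is studied, under hypotheses on $\rhobar$, by Deo \cite{Deo21} and Zhang \cite[Proposition 5.2.2]{Zha25}. For $n = 2$ and $F$ totally real, Pan \cite[Lemma 7.4.8]{Pan22} bounds the connectedness dimension after localising at a prime where the representation is irreducible. Zhang \cite{Zha24} bounds the dimension of the components through suitable primes, and leaves open the case of a general component of the ring that he considers. For multiplicity free $\rhobar$ of any dimension, Wang-Erickson \cite{WE20} describes the special fibre of $\Rps$ as a ring of invariants and deduces dimension bounds, in which a single obstruction class may count as many equations. Theorem \ref{thm_intro} needs no hypothesis on $n$, on $p$, on multiplicities, or on class groups.

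The difficulty is as follows. The space of all representations with residual semisimplification $\rhobar$ is cut out by the expected number of equations, and $\Spec \Rps$ is essentially its quotient by a reductive group. However, the quotient map contracts all iterated extensions of the constituents of $\rhobar$ to a point. For a $p$-adic local field this locus is small, a fact which is central to \cite{BIP23}. For a number field its dimension grows with $S$ and with the ranks of class groups, and it can be far larger than the expected dimension of the whole space. Bounds proved before taking the quotient then say nothing about the quotient.

Our proof has two ingredients. The first is to replace $\Rps$ by the complex $C$ of derived invariants of the Koszul complex of the equations. It lies in non-positive degrees and satisfies $H^0(C) = \Rps$. This is a consequence of Donkin's theory of good filtrations, which is used in a similar way for derived character rings in \cite{Zhu20}.

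The second, and the main point, is that $C$ is self-dual, with shift $e$. We add a framing vector, which replaces the singular quotient by a smooth scheme that is projective over it, and apply Grothendieck duality. The error terms are local cohomology groups along unstable strata. We show that they vanish by looking at weights, in the manner of Teleman \cite{Tel00} and Halpern-Leistner \cite{HL15}. The relevant weight is an Euler characteristic, so it is given by Tate's formula and depends only on the infinite places, however large the individual cohomology groups may be. This step can be viewed as an integral form, for quivers, of Van den Bergh's theorem on Cohen--Macaulay modules of covariants in characteristic 0 \cite{VdB91}.

The paper is arranged as follows. In \S\ref{sec_complexes} we explain why a self-dual complex gives the three conclusions of Theorem \ref{thm_intro}. In \S\ref{sec_quivers} we construct such a complex from a quiver with relations. In \S\ref{sec_pseudo} we identify its $H^0$ with a pseudodeformation ring. The applications, to Galois groups and to finitely presented groups, are in \S\ref{sec_main}.

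\subsection{Notation}

We fix $\cO$ and $k$ as above, and a uniformiser $\varpi$. The letter $\Lambda$ denotes a power series ring over $\cO$ in finitely many (possibly zero) variables, and $\cC_\Lambda$ is the category of Artinian local $\Lambda$-algebras with residue field $k$. Unadorned tensor products are over $\Lambda$. We write $h^i = \dim_k H^i$. Cohomology of profinite groups is continuous, and cohomology of group schemes is as in \cite[I.4]{Jan03}.

We say that a Noetherian local ring $A$ is \emph{connected in dimension $c$} if $\dim X_1 \cap X_2 \geq c$ whenever $\Spec A$ is the union of proper closed subsets $X_1, X_2$. If $A$ is complete, we write $\omega_A$ for its normalised dualising complex and $C^\dagger = \mathrm{R}\Hom_A(C, \omega_A)$. Our reference for duality is \cite{Har66}.

\section{Self-dual complexes}\label{sec_complexes}

\begin{definition}\label{def_model}
Let $A$ be a complete Noetherian local ring. A \emph{self-dual model of dimension $e$} for $A$ consists of a complete Noetherian local ring $A'$ surjecting onto $A$ and a complex $C$ of $A'$-modules, with bounded and finitely generated cohomology, such that:
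\begin{enumerate}
\item $H^i(C) = 0$ for $i > 0$, and $H^0(C) \cong A$;
\item every $H^i(C)$ is supported on $\Spec A$;
\item $C^\dagger \cong C[e]$ in the derived category of $A'$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop_model}
Suppose that $A$ has a self-dual model of dimension $e$. Then every irreducible component of $\Spec A$ has dimension at least $e$, and $A$ is connected in dimension $e-1$. If $\dim A = e$, then $A$ is Gorenstein.
\end{proposition}

\begin{proof}
Let $\fp$ be a prime of $A'$. By local duality, $H^i_\fp(C_\fp)$ is the Matlis dual of $H^{-i-\dim A'/\fp}(C^\dagger)_\fp \cong H^{e-i-\dim A'/\fp}(C)_\fp$. Therefore
\begin{equation}\label{eqn_depth}
H^i_\fp(C_\fp) = 0 \quad \text{for } i < e - \dim A'/\fp.
\end{equation}
If $\fp$ is a generic point of $\Spec A$, then $C_\fp$ has cohomology of finite length, so $H^0_\fp(C_\fp) = A_\fp \neq 0$. This gives $\dim A'/\fp \geq e$.

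For the second assertion we use the argument of \cite{Har62}. Suppose that $\Spec A = X_1 \cup X_2$ with $X_1, X_2$ proper and closed. Shrinking them, we may assume that they are non-empty unions of irreducible components, with no component in common. Let $\fp$ be a generic point of $X_1 \cap X_2$, and suppose that $\dim A'/\fp \leq e-2$. By (\ref{eqn_depth}) and the Mayer--Vietoris sequence,
\[ A_\fp \cong H^0(C_\fp) = H^0_{X_1}(C_\fp) \oplus H^0_{X_2}(C_\fp). \]
A cyclic module over a local ring is indecomposable, so $A_\fp$ is supported on just one of $X_1, X_2$. This is impossible, because $\fp$ lies on a component of each.

Finally suppose that $\dim A = e$. If $M$ is a finite $A'$-module of dimension at most $e$, then $M^\dagger$ lies in degrees $\geq -e$. Since $C$ lies in degrees $\leq 0$, it follows that $C^\dagger$ lies in degrees $\geq -e$, and so $C \cong C^\dagger[-e]$ lies in degrees $\geq 0$. Hence $C \cong A$, and the dualising complex $A^\dagger$ of $A$ has a single cohomology module, which is isomorphic to $A$.
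\end{proof}

\section{Quivers with relations}\label{sec_quivers}

In this section we fix the following data:
\begin{itemize}
\item A quiver $Q$ with vertices $1, \dots, d$, having $a_{ij}$ arrows from $i$ to $j$.
\item A finite family $f$ of relations, $b_{ij}$ of them from $i$ to $j$. A \emph{relation} from $i$ to $j$ is a possibly infinite $\Lambda$-linear combination of paths from $i$ to $j$, in which the coefficient of the path of length 0 (if $i = j$) lies in $\fm_\Lambda$. It is allowed to be zero.
\item A vector $m = (m_1, \dots, m_d)$ of positive integers.
\end{itemize}
We set $q_{ij} = a_{ij} - b_{ij}$ for $i \neq j$ and $q_{ii} = a_{ii} - b_{ii} - 1$. For $\alpha, \beta \in \Z^d$ we write $q(\alpha, \beta) = \sum_{i,j} q_{ij} \alpha_i \beta_j$ and $|\alpha| = \sum_i \alpha_i$.

\begin{definition}
An integer matrix $(q_{ij})$ is \emph{admissible for $m$} if it is symmetric and $q(\alpha, \beta) > 0$ whenever $m = \alpha + \beta$ with $\alpha, \beta \in \Z_{\geq 0}^d$ both non-zero.
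\end{definition}

\subsection{Invariants}\label{subsec_invariants}

Let $E_i = \Lambda^{m_i}$, let $G = \prod_i \GL(E_i)$, a group scheme over $\Lambda$, and let
\[ V = \bigoplus_{i,j} \Hom(E_i, E_j)^{a_{ij}}, \qquad W = \bigoplus_{i,j} \Hom(E_i, E_j)^{b_{ij}}. \]
We use the same letters for the associated affine spaces. Let $B = \Lambda[V] = \Sym V^*$ and $R = B^G$. We need two facts, which hold for every finite quiver.
\begin{itemize}
\item[(I1)] The graded $\Lambda$-algebra $R$ is finitely generated, and $(B \otimes M)^G$ is a finite $R$-module for every $G$-module $M$ that is finite free over $\Lambda$ \cite[Theorem 2]{Ses77}.
\item[(I2)] We have $H^i(G, B) = 0$ for $i > 0$, and $R$ is generated by the coefficients of the characteristic polynomials of the oriented cycles of $Q$ \cite{Don92, Don94}.
\end{itemize}
In the references, (I2) is proved over an algebraically closed field, where $B$ has a good filtration. To pass to $\Lambda$, note that each graded piece of $B$ is defined over $\Z$, where its cohomology groups are finitely generated \cite[II.B.5]{Jan03}. By the universal coefficient theorem they vanish in positive degree. Formation of invariants therefore commutes with base change, and Nakayama's lemma applies in each degree.

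Let $\hR$ be the completion of $R$ at the maximal ideal $\fm_\Lambda + R_{>0}$, and let $\hB = B \otimes_R \hR$. If $N$ is a finite graded $R$-module, then $N \otimes_R \hR$ is the product of the graded pieces of $N$. By (I1), evaluating the relations on the universal representation of $Q$ therefore gives an element
\[ f \in (B \otimes W)^G \otimes_R \hR = (\hB \otimes W)^G, \]
or equivalently a $G$-equivariant homomorphism $f^* : \Sym W^* \to \hB$. We define
\[ I = \operatorname{im}\left( 1 \otimes f^* : (\hB \otimes \Sym^{>0} W^*)^G \to \hR \right), \qquad R_{Q,f} = \hR / I. \]
The ideal $I$ is proper, because $f$ vanishes at the point $0 \in V(k)$. The goal of this section is the following result.

\begin{theorem}\label{thm_quiver}
If $(q_{ij})$ is admissible for $m$, then $R_{Q,f}$ has a self-dual model of dimension $\dim \Lambda + 1 + q(m,m)$.
\end{theorem}

For an example, take $d = 2$, $m = (1,1)$ and $\Lambda = \cO[[u_1, u_2, v_1, v_2]]$, with arrows $x_1, x_2$ from 1 to 2, arrows $y_1, y_2$ from 2 to 1, and relations $u_1 x_1 + u_2 x_2$ and $v_1 y_1 + v_2 y_2$. If $z$ is the matrix $(x_s y_t)$, then $R_{Q,f} = \Lambda[[z]]/(\det z, uz, zv)$. This ring has the expected dimension 6. It is defined by five independent quadrics in codimension 3, so it is Gorenstein but not a complete intersection.

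\subsection{The Koszul complex}

Let $K$ be the Koszul complex of $f$, with $\hB \otimes \wedge^j W^*$ in degree $-j$. It is a bounded complex of $G$-modules, and we define a complex of $\hR$-modules by
\[ C = \RG(G, K). \]

\begin{lemma}\label{lem_connective}
We have $H^i(C) = 0$ for $i > 0$ and $H^0(C) = R_{Q,f}$. Every $H^i(C)$ is supported on $\Spec R_{Q,f}$.
\end{lemma}

\begin{proof}
Let $\cB$ be the normalised bar complex. It has $\hB \otimes (\Sym^{>0} W^*)^{\otimes j}$ in degree $-j$, and differential
\[ b[u_1 | \cdots | u_j] \mapsto b f^*(u_1) [u_2 | \cdots | u_j] + \sum_{t=1}^{j-1} (-1)^t\, b[u_1 | \cdots | u_t u_{t+1} | \cdots | u_j]. \]
Antisymmetrisation defines an equivariant map of complexes $K \to \cB$. Give both sides the increasing filtration by total degree in $W^*$. On the $N$th graded pieces, our map is obtained by extension of scalars from the standard quasi-isomorphism between $\wedge^N W^*[N]$ and the degree $N$ part of the bar complex computing $\operatorname{Tor}^{\Sym W^*}(\Lambda, \Lambda)$. Consequently $K \to \Fil_N \cB$ is a quasi-isomorphism for every $N \geq \rk W$.

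The complex $\Fil_N \cB$ is bounded, and its term in degree $-j$ is a direct summand of $\Lambda[V \oplus W^j] \otimes_R \hR$. Now $V \oplus W^j$ is again the space of representations of a quiver, and $\hR$ is flat over $R$, so these terms are $G$-acyclic by (I2). Thus $C \cong (\Fil_N \cB)^G$ for all large $N$, which proves the first sentence.

Any $a \in I$ lies in the ideal of $\hB$ generated by $f^*(W^*)$, and so kills the cohomology of $K$. Hence $C[1/a] = \RG(G, K[1/a]) = 0$. This proves the second sentence.
\end{proof}

\subsection{Framings}

Let $L = \bigoplus_i E_i$. A point of $V \times L$ is a representation $x$ of $Q$ together with a vector $v_i \in E_i$ for each $i$. For $0 \leq t \leq |m|$, let $U_t \subset V \times L$ be the open subscheme where the subrepresentation generated by $v = (v_i)$ has total dimension at least $t$. Thus $U_0 = V \times L$, and $U = U_{|m|}$ is the locus where $v$ generates. The following construction is well known over a field \cite{Kin94, ER09}.

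\begin{lemma}\label{lem_framed}
There is a $G$-torsor $U \to H$, where $H$ is a scheme that is smooth over $\Lambda$ and projective over $R$.
\end{lemma}

\begin{proof}
Let $H = \Proj \bigoplus_{t \geq 0} \left( \Lambda[V \times L] \otimes (\det L)^{\otimes t} \right)^G$. The scalars in $G$ act trivially on $V$ and with weight 1 on $L$, so the degree 0 part of this graded ring is $R$. By \cite{Ses77}, $H$ is projective over $R$, and the semistable locus in $V \times L$ surjects onto it.

For each $i$, choose $m_i$ paths ending at $i$. Applying these paths to $v$ and taking determinants gives an equivariant map $\Delta : V \times L \to \det L$. The open sets $\{ \Delta \neq 0 \}$ cover $U$. On each of them the chosen vectors are bases of the $E_i$, so there is an equivariant map to $G$, and the open set is a trivial $G$-torsor over its quotient.

It remains to see that a geometric point $y \notin U$ is unstable. Let $\lambda(s) \in G$ act as the identity on the subrepresentation generated by $v$ and by $s$ on a complement. Then $\lambda(s) y$ has a limit as $s \to \infty$, whereas $\lambda$ has positive weight on $\det L$. Every section of positive degree therefore vanishes at $y$.
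\end{proof}

We next describe the complement of $U$. Let $m = \alpha + \beta$ with $\alpha, \beta \in \Z^d_{\geq 0}$ and $\beta \neq 0$. Choose decompositions $E_i = E_i' \oplus E_i''$ with summands of ranks $\alpha_i$ and $\beta_i$. Let $P \subset G$ be the stabiliser of the $E_i'$, and let $\lambda_\alpha : \mathbb{G}_m \to P$ act with weight 0 on each $E'_i$ and weight 1 on each $E''_i$. Let $\overline{Y} \subset V \times L$ be the linear subspace of pairs $(x,v)$ such that $x$ preserves $E' = (E_i')$ and $v_i \in E_i'$ for each $i$. Let $Y \subset \overline{Y}$ be the open subscheme where $v$ generates $E'$. The weights of $\lambda_\alpha$ on $\overline{Y}$ are $0$ and $-1$, and its only weight on
\[ (V \oplus L)/\overline{Y} = \bigoplus_{i,j} \Hom(E'_i, E''_j)^{a_{ij}} \oplus \bigoplus_i E''_i \]
is 1.

On $V \times L$, form the quotient of the universal representation by the subrepresentation that $v$ generates. Let $\Sigma_\alpha$ be the locally closed subscheme, defined by Fitting ideals, over which the $i$th component of this quotient is locally free of rank $\beta_i$ for each $i$. It is closed in $U_{|\alpha|}$, and $U_t - U_{t+1}$ is the disjoint union of the $\Sigma_\alpha$ with $|\alpha| = t$. The generated subrepresentation defines an equivariant map $\Sigma_\alpha \to G/P$ with fibre $Y$, so $\Sigma_\alpha = G \times^P Y$. In particular $\Sigma_\alpha$ is smooth over $\Lambda$. If it is non-empty, its codimension is
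\[ \nu_\alpha = \sum_{i,j} a_{ij} \alpha_i \beta_j + |\beta| - \sum_i \alpha_i \beta_i. \]

If $M$ is a $G$-module that is finite free over $\Lambda$, we also write $M$ for the associated equivariant vector bundle on $V \times L$, and for its descent to $H$.

\begin{lemma}\label{lem_vanishing}
Suppose that every weight of $\lambda_\alpha$ on $M$ is greater than $-\nu_\alpha$. Then the $G$-equivariant cohomology of $M$ on $U_{|\alpha|}$ with supports in $\Sigma_\alpha$ vanishes in all degrees.
\end{lemma}

\begin{proof}
We may assume that $\Sigma_\alpha$ is non-empty. It is regularly embedded; let $\cN$ be its normal bundle. The local cohomology sheaves of $M$ along $\Sigma_\alpha$ vanish except in degree $\nu_\alpha$. In that degree there is an increasing, exhaustive, equivariant filtration with graded pieces
\[ \mathcal{G}_t = M \otimes \det \cN \otimes (\Sym^t \cN^*)^* \qquad (t \geq 0). \]
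Cohomology commutes with filtered colimits and $[\Sigma_\alpha/G] = [Y/P]$, so it is enough to show that $H^i(P, H^j(Y, \mathcal{G}_t)) = 0$ for all $i, j, t$.

The bundle $\cN|_Y$ is a quotient of the constant bundle with fibre $(V \oplus L)/\overline{Y}$, which has weight 1. It follows that $\mathcal{G}_t|_Y$ is a $\lambda_\alpha$-equivariant quotient of a constant bundle whose weights are those of $M$ increased by $\nu_\alpha + t$. These are positive. The weights of $\Lambda[\overline{Y}]$ are non-negative. Moreover, $Y$ is covered by finitely many principal open subsets of $\overline{Y}$ defined by functions of weight 0, namely the analogues for $E'$ of the determinants $\Delta$ above. The \v{C}ech complex of this cover shows that the $P$-module $N = H^j(Y, \mathcal{G}_t)$ has only positive weights.

The unipotent radical $P_u = \bigoplus_i \Hom(E_i'', E_i')$ of $P$ has weight $-1$, so $\Lambda[P_u]$ has non-negative weights. The Hochschild complex then shows that $H^*(P_u, N)$ has only positive weights. Since $\lambda_\alpha$ is central in $P/P_u$, we have $H^*(P/P_u, H^*(P_u, N)) = 0$, and hence $H^*(P, N) = 0$.
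\end{proof}

\subsection{Duality}

Let $\widehat{H} = H \times_{\Spec R} \Spec \hR$, and let $\pi : \widehat{H} \to \Spec \hR$ be the projection. The complex $K$ pulls back to $\Spec \hB \times L$, and its restriction to the locus where $v$ generates descends to a complex of vector bundles $\mathcal{K}$ on $\widehat{H}$.

\begin{proposition}\label{prop_comparison}
Suppose that $(q_{ij})$ is admissible for $m$. Then
\[ \RG(\widehat{H}, \mathcal{K}) \cong C \qquad \text{and} \qquad \RG(\widehat{H}, \mathcal{K} \otimes \det L^*) \cong C[1 - |m|]. \]
\end{proposition}

\begin{proof}
The weights of $\lambda_\alpha$ on $W^*$ lie in $\{-1, 0, 1\}$, and $-1$ occurs with multiplicity $\sum b_{ij} \alpha_i \beta_j$. Any weight $w$ of $\lambda_\alpha$ on an exterior power of $W^*$ therefore satisfies
\begin{equation}\label{eqn_weights}
w + \nu_\alpha \geq q(\alpha, \beta) + |\beta|.
\end{equation}
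The right-hand side is positive for every $\alpha \neq m$, including $\alpha = 0$. We apply Lemma \ref{lem_vanishing} to each $\wedge^j W^*$ and make the flat base change $R \to \hR$. This shows that the equivariant cohomology of the pullback of $K$ is unchanged by restriction from $U_t$ to $U_{t+1}$, for every $t < |m|$. Thus
\[ \RG(\widehat{H}, \mathcal{K}) = \RG(G, K \otimes \Sym L^*). \]
Only the part of a $G$-module on which the scalars act trivially contributes to its cohomology. Here that part is $K$, which gives the first isomorphism.

Twisting by $\det L^*$ lowers the weights of $\lambda_\alpha$ by $|\beta|$, so the lower bound in (\ref{eqn_weights}) becomes $q(\alpha, \beta)$. By admissibility, Lemma \ref{lem_vanishing} still applies to every stratum except $\Sigma_0 = V \times \{0\}$. We obtain an exact triangle
\[ \RG(G, K \otimes \det L^* \otimes N)[-|m|] \to \RG(G, K \otimes \det L^* \otimes \Sym L^*) \to \RG(\widehat{H}, \mathcal{K} \otimes \det L^*), \]
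where $N = \det L \otimes \bigoplus_{t \geq 0} (\Sym^t L^*)^*$ is the local cohomology of $\Sym L^*$ along the origin. The middle term is zero, because the scalars act on its coefficients with negative weights. In the first term only $t = 0$ contributes, and it gives $C[-|m|]$. This proves the second isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_quiver}]
We show that $(\hR, C)$ is a self-dual model. The morphism $\pi$ is projective, so $C$ has bounded and finitely generated cohomology by Proposition \ref{prop_comparison}. Lemma \ref{lem_connective} gives conditions (1) and (2) of Definition \ref{def_model}.

The scheme $H$ is smooth over $\Lambda$ of relative dimension $h = \rk V + |m| - \sum_i m_i^2$. Its canonical bundle is $\det V^* \otimes \det L^*$, since the adjoint representation of $G$ has trivial determinant. The $!$-pullback of $\omega_\Lambda = \Lambda[\dim \Lambda]$ to $R$ is normalised at the maximal ideal $\fm_\Lambda + R_{>0}$, so its completion is $\omega_{\hR}$. By flat base change,
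\[ \pi^! \omega_{\hR} = \det V^* \otimes \det L^* \, [h + \dim \Lambda]. \]
The dual of the Koszul complex is $\mathcal{K} \otimes \det W\,[-\rk W]$. The character $\det V \otimes \det W^*$ of $G$ is
\[ (g_i)_i \mapsto \prod_{i,j} \left( \det(g_j)^{m_i} \det(g_i)^{-m_j} \right)^{a_{ij} - b_{ij}}, \]
which is trivial because $(q_{ij})$ is symmetric. Grothendieck duality and the two isomorphisms of Proposition \ref{prop_comparison} now give
\begin{align*}
C^\dagger &\cong \RG(\widehat{H}, \mathcal{K} \otimes \det L^*)[h + \dim \Lambda - \rk W] \\
&\cong C[\dim \Lambda + 1 + \rk V - \rk W - \textstyle\sum_i m_i^2].
\end{align*}
The last shift is $\dim \Lambda + 1 + q(m,m)$, as required.
\end{proof}

\section{Pseudodeformations}\label{sec_pseudo}

We use determinants in the sense of \cite{Che14}, and recall the following properties of a determinant $D : T \otimes A \to A$ of dimension $n$, where $T$ is a $\Lambda$-algebra and $A$ is a commutative $\Lambda$-algebra.
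\begin{itemize}
\item[(D1)] $D$ factors through the quotient by the two-sided ideal $\ker D$. This ideal consists of the $y$ such that $D(1 + yz) = 1$ for every commutative $A$-algebra $A'$ and every $z \in T \otimes A'$ \cite[Lemma 1.19]{Che14}.
\item[(D2)] If $A$ is an algebraically closed field, then $D$ comes from a unique semisimple representation \cite[Theorem 2.12]{Che14}.
\item[(D3)] The determinants of the free algebra on $N$ generators are represented by $\Lambda[M_n^N]^{\GL_n}$. This is obtained by base change from the same statement over $\Z$ (\cite{Don92, Vac08}; see \cite[Theorem 1.15]{Che14}).
\item[(D4)] Let $A \in \cC_\Lambda$. If $T$ is finitely generated, or if $D$ is a continuous determinant of a profinite group, then $(T \otimes A)/\ker D$ is finite (\cite[Proposition 2.13]{WE18}, \cite[Lemma 2.33]{Che14}). Its radical is the preimage of the kernel of the residual determinant \cite[Lemma 2.10]{Che14}.
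\end{itemize}
Fix positive integers $n_i, m_i$ ($1 \leq i \leq d$), and let $n = \sum_i m_i n_i$. Let $\overline{T} = \prod_i M_{n_i}(k)$, with the determinant $\overline{D} = \prod_i \det_i^{m_i}$. We consider profinite $\Lambda$-algebras $T$ equipped with a continuous surjection $T \to \overline{T}$ whose kernel $\fr_T$ is pro-nilpotent. For $A \in \cC_\Lambda$, let $\Ps_T(A)$ be the set of determinants $T \otimes A \to A$ which lift $\overline{D}$ and factor through the quotient of $T$ by an open ideal.

\subsection{Path algebras}

Let $Q$ and $f$ be as in \S\ref{sec_quivers}. Let $T_Q^\circ$ be the tensor algebra over $\prod_i M_{n_i}(\Lambda)$ of the bimodule $\bigoplus_{i,j} M_{n_j \times n_i}(\Lambda)^{a_{ij}}$, and let $T_Q$ be the product of its graded pieces. If $\epsilon_i \in M_{n_i}(\Lambda)$ is the first diagonal matrix unit, then $\epsilon_j T_Q \epsilon_i$ is the module of formal linear combinations of paths from $i$ to $j$. We may therefore regard the relations as elements of $\fr_{T_Q}$. Let $T_{Q,f}$ be the quotient of $T_Q$ by the closed two-sided ideal that they generate.

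\begin{proposition}\label{prop_path}
The functor $\Ps_{T_{Q,f}}$ is pro-represented by $R_{Q,f}$.
\end{proposition}

\begin{proof}
We begin with the case of no relations. Choose a surjection $\Phi \to T_Q^\circ$ from a finitely generated free $\Lambda$-algebra, and let $\widehat{\Phi}$ be the completion of $\Phi$ along the kernel of $\Phi \to \overline{T}$. By (D3) and (D4), $\Ps_{\widehat{\Phi}}$ is pro-represented by a completed local ring of $\Lambda[M_n^N]^{\GL_n}$. This ring of invariants is normal and excellent, so its completed local rings are domains. The surjection $\widehat{\Phi} \to T_Q$ has a continuous section, obtained by lifting first the matrix units and then the arrows. Thus $\Ps_{T_Q}$ is a retract of $\Ps_{\widehat{\Phi}}$, and is pro-represented by a complete Noetherian local domain $R_0$.

The algebra $T_Q^\circ$ acts on $\bigoplus_i B^{n_i} \otimes E_i$ through the universal representation of $Q$. The characteristic polynomials of this action have coefficients in $R$, so its determinant is defined over $R$ \cite[Corollary 1.14]{Che14}. The action respects the gradings. Hence, modulo any power of $\fm_{\hR}$, all elements of sufficiently large degree lie in the kernel of the determinant. We obtain a homomorphism $\phi : R_0 \to \hR$. If $c \in \epsilon_i T_Q^\circ \epsilon_i$ is an oriented cycle, then its characteristic polynomial is $X^{n - m_i}$ times its characteristic polynomial on $E_i$. By (I2), $\phi$ is surjective.

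Let $\Omega$ be an algebraic closure of the fraction field of $R_0$. By (D2), the universal determinant comes from a representation of $T_Q^\circ$ over $\Omega$. In it $\epsilon_i$ has rank $m_i$, as one sees by reducing its characteristic polynomial modulo $\fm_{R_0}$. The representation therefore comes from a point of $V(\Omega)$. The resulting map $R \to \Omega$ sends the generators in (I2) into $\fm_{R_0}$, so it extends to a local homomorphism $\psi : \hR \to R_0$. By construction $\psi \phi$ preserves the universal determinant on the dense subalgebra $T_Q^\circ$, so it is the identity. Hence $\phi$ is an isomorphism.

For the general case, let $Q'$ be obtained from $Q$ by adding an arrow from $i$ to $j$ for each relation from $i$ to $j$. There are two continuous retractions $\sigma_0, \sigma_1 : T_{Q'} \to T_Q$, which send each new arrow to 0 and to the corresponding relation, respectively. We claim that $D \in \Ps_{T_Q}(A)$ factors through $T_{Q,f}$ if and only if $D \sigma_0 = D \sigma_1$. The condition is clearly necessary. Conversely, $\sigma_1(\ker \sigma_0)$ is a closed two-sided ideal containing the relations. If $y \in \ker \sigma_0$ and $z \in T_Q \otimes A'$, then the condition gives
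\[ D(1 + \sigma_1(y) z) = D\sigma_1(1 + yz) = D\sigma_0(1 + yz) = 1. \]
The claim now follows from (D1).

By the first part of the proof, $\Ps_{T_{Q'}}$ is pro-represented by the completion of $\Lambda[V \oplus W]^G$. The maps to $\hR$ induced by $\sigma_0$ and $\sigma_1$ send an invariant $\varphi(x,w)$ to $\varphi(x,0)$ and $\varphi(x, f(x))$, as can be checked on the generators in (I2). The differences of these elements generate the ideal $I$ of \S\ref{subsec_invariants}.
\end{proof}

\subsection{Profinite groups}

Let $\Gamma$ be a profinite group and let $\rhobar = \bigoplus_i \rhobar_i^{m_i}$, where the $\rhobar_i : \Gamma \to \GL_{n_i}(k)$ are continuous, absolutely irreducible and pairwise non-isomorphic. Let $M_{ij} = \Hom_k(\rhobar_i, \rhobar_j)$; these are also the simple $\overline{T}$-bimodules over $k$. We assume that $H^1(\Gamma, M_{ij})$ and $H^2(\Gamma, M_{ij})$ are finite for all $i, j$. The ring $\Rps$ pro-represents the functor on $\cC_\cO$ of continuous determinants of $\Gamma$ lifting that of $\rhobar$.

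In order to treat fixed determinants later, we allow a central extension
\[ 1 \to Z \to \Gamma' \to \Gamma \to 1, \qquad Z \cong \Z_p^\delta \quad (\delta \geq 0), \]
and take $\Lambda = \cO[[Z]]$. The $\rhobar_i$ define a surjection $\cO[[\Gamma']] \to \overline{T}$. Let $T$ be the inverse limit of those finite continuous quotients of $\cO[[\Gamma']]$ in which the kernel of this surjection becomes nilpotent. If $T'$ is another profinite $\Lambda$-algebra of the kind considered above, then continuous $\Lambda$-algebra maps $T \to T'$ over $\overline{T}$ correspond to continuous homomorphisms $\Gamma' \to T'^\times$ which lift $(\rhobar_i)_i$ and restrict to the tautological character of $Z$.

The next lemma is the non-commutative form of Mazur's obstruction argument \cite{Maz89}. See \cite{WE20} for a more precise statement over $k$.

\begin{lemma}\label{lem_presentation}
Let $a_{ij} = h^1(\Gamma, M_{ij})$, and choose integers $b_{ij} \geq h^2(\Gamma, M_{ij})$. Then $T \cong T_{Q,f}$ for a quiver with $a_{ij}$ arrows and $b_{ij}$ relations from $i$ to $j$.
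\end{lemma}

\begin{proof}
Lift the matrix units of $\overline{T}$ to $T$. By the universal property of $T$, continuous $\Lambda$-linear derivations $T \to M_{ij}$ correspond to continuous 1-cocycles of $\Gamma$, and inner derivations to coboundaries. Every $k$-linear derivation of $\overline{T}$ is inner. It follows that $M_{ij}$ has multiplicity $a_{ij}$ in the quotient of $\fr_T$ by the closure of $\fr_T^2 + \fm_\Lambda T$. Lifting generators of this bimodule gives a surjection $T_Q \to T$ whose kernel $\cJ$ is contained in $\fr^2 + \fm_\Lambda T_Q$, where $\fr = \fr_{T_Q}$.

Choose a continuous map of sets $\tau : \Gamma' \to T_Q^\times$ which lifts $\Gamma' \to T^\times$ and satisfies $\tau(z \gamma) = z \tau(\gamma)$ for $z \in Z$. Let $u : \cJ \to M_{ij}$ be a continuous map of $T_Q$-bimodules. Then
\[ (\gamma_1, \gamma_2) \mapsto u\left( \tau(\gamma_1) \tau(\gamma_2) \tau(\gamma_1 \gamma_2)^{-1} - 1 \right) \]
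is a 2-cocycle of $\Gamma$, whose class $o(u) \in H^2(\Gamma, M_{ij})$ depends linearly on $u$. Let $0 \to M_{ij} \to T_u \to T \to 0$ be the square-zero extension obtained from $T_Q \to T$ by pushout along $u$.

Suppose that $o(u) = 0$. Then the image of $\tau$ in $T_u^\times$ can be corrected, by a cochain of $\Gamma$, to a homomorphism. This gives a $\Lambda$-algebra section $T \to T_u$. The natural map $T_Q \to T_u$ and the composite $T_Q \to T \to T_u$ differ by a $\Lambda$-linear derivation $T_Q \to M_{ij}$ which extends $u$. Such a derivation kills $\fr^2 + \fm_\Lambda T_Q$, so $u = 0$.

Thus $o$ is injective, and $M_{ij}$ has multiplicity at most $h^2(\Gamma, M_{ij})$ in the quotient of $\cJ$ by the closure of $\fr \cJ + \cJ \fr$. Each copy of $M_{ij}$ is generated by the image of one element of $\epsilon_j \cJ \epsilon_i$, and by Nakayama's lemma these elements generate $\cJ$ as a closed ideal. We make up the number of relations to $b_{ij}$ by adding zeros.
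\end{proof}

\begin{theorem}\label{thm_profinite}
Suppose that $(q_{ij})$ is admissible for $m$ and that
\[ q_{ij} \leq h^1(\Gamma, M_{ij}) - h^0(\Gamma, M_{ij}) - h^2(\Gamma, M_{ij}) \quad \text{for all } i, j. \]
\begin{enumerate}
\item The ring $\Rps$ has a self-dual model of dimension $2 + q(m,m)$.
\item Suppose in addition that $p \nmid n$ and that $H^2(\Gamma, \Z_p)$ is finitely generated of rank $\delta$. Then $\Rps$ also has a self-dual model of dimension $2 + \delta + q(m,m)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Schur's lemma, $h^0(\Gamma, M_{ij})$ is 1 if $i = j$ and 0 otherwise. We can therefore choose the $b_{ij}$ in Lemma \ref{lem_presentation} so that $(q_{ij})$ is the matrix attached to $(Q,f)$ in \S\ref{sec_quivers}. By Proposition \ref{prop_path} and Theorem \ref{thm_quiver}, the ring pro-representing $\Ps_T$ has a self-dual model of dimension $\dim \Lambda + 1 + q(m,m)$. If $Z$ is trivial, then this ring is $\Rps$, by (D4). This proves (1).

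For (2), let $\Gamma'$ be the extension by $Z = \Z_p^\delta$ defined by classes $c_1, \dots, c_\delta$ which form a basis of $H^2(\Gamma, \Z_p)$ modulo torsion. If $(\eta_1, \dots, \eta_\delta) : Z \to \Z/p^t$ extends to a continuous homomorphism on $\Gamma'$, then $\sum_s \eta_s c_s = 0$ in $H^2(\Gamma, \Z/p^t)$. Since $H^2(\Gamma, \Z_p)/p^t$ injects into this group, every $\eta_s$ is zero. Thus $Z$ is killed by every continuous homomorphism from $\Gamma'$ to a finite abelian group.

Now let $D \in \Ps_T(A)$, and let $\zeta : Z \to 1 + \fm_A$ be the tautological character. The restriction of $D$ to $\Gamma'$ is a character with values in $A^\times$, so $\zeta(z)^n = D(z) = 1$ for $z \in Z$. As $p \nmid n$, the character $\zeta$ is trivial. Therefore $\Ps_T(A)$ is empty unless $\Lambda \to A$ factors through the augmentation $\Lambda \to \cO$, in which case it is the set of continuous determinants of $\Gamma$ lifting that of $\rhobar$. So $\Ps_T$ is again pro-represented by $\Rps$, and now $\dim \Lambda = 1 + \delta$.
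\end{proof}

\section{The main theorems}\label{sec_main}

We return to the setting of the introduction, with $\Gamma = G_{F,S}$ and $e$ as in (\ref{eqn_e}). Let $r_1$ and $r_2$ be the numbers of real and complex places of $F$.

\begin{theorem}\label{thm_main}
Let $\rhobar : G_{F,S} \to \GL_n(k)$ be a direct sum of absolutely irreducible continuous representations.
\begin{enumerate}
\item Every irreducible component of $\Spec \Rps$ has dimension at least $e$.
\item The ring $\Rps$ is connected in dimension $e-1$.
\item If $\rhobar$ is not totally even and $\dim \Rps = e$, then $\Rps$ is Gorenstein.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $q_{ij} = h^1(\Gamma, M_{ij}) - h^0(\Gamma, M_{ij}) - h^2(\Gamma, M_{ij})$. These groups are finite, and Tate's Euler characteristic formula \cite[Theorem I.5.1]{Mil06}, which is valid also for $p = 2$, gives
\[ q_{ij} = \sum_{v \mid \infty} \left( [F_v : \R] \dim M_{ij} - h^0(G_{F_v}, M_{ij}) \right). \]
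In particular $e = 2 + q(m,m)$. The matrix $(q_{ij})$ is symmetric, because $M_{ji}$ is dual to $M_{ij}$ and each $G_{F_v}$ is cyclic.

A decomposition $m = \alpha + \beta$ with $\alpha, \beta \neq 0$ corresponds to a decomposition $\rhobar = \rhobar_\alpha \oplus \rhobar_\beta$. The integer $q(\alpha, \beta)$ is given by the displayed formula with $\Hom(\rhobar_\alpha, \rhobar_\beta)$ in place of $M_{ij}$. It is positive unless $F$ is totally real and every complex conjugation acts trivially on this module. In that case every complex conjugation acts on $\rhobar_\alpha$ and $\rhobar_\beta$ by a common scalar, so $\rhobar$ is totally even. Thus $(q_{ij})$ is admissible if $\rhobar$ is not totally even. It is also admissible if $\rhobar$ is irreducible, there being no decomposition to consider. In these cases the theorem follows from Theorem \ref{thm_profinite}(1) and Proposition \ref{prop_model}.

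It remains to prove (1) and (2) when $\rhobar$ is reducible and totally even, so that $e = 2$. Let $\kappa : \Gamma \to \cO[[X]]^\times$ be the universal character of the cyclotomic $\Z_p$-extension, and choose $\gamma$ with $\kappa(\gamma) = 1 + X$. Twisting by $\kappa$ gives a map $\Rps \to \Rps[[X]]$ which is the identity modulo $X$. If $\fq$ is a minimal prime, then the kernel of $\Rps \to (\Rps/\fq)[[X]]$ is a prime contained in $\fq$, and so equals $\fq$. Every minimal prime is therefore contained in the kernel $\fp$ of $\Rps \to k[[X]]$. This last map is finite, because it sends the determinant of $\gamma$ to a non-zero multiple of $(1+X)^n$. Hence $\dim \Rps/\fp = 1$, which proves (2).

If (1) failed, then $\fp$ would be the only minimal prime and $\Rps$ would have dimension 1. However, twisting two complementary summands of $\rhobar$ independently gives a map $\Rps \to k[[X_1, X_2]]$. Modulo any prime containing the image of $\fm_{\Rps}$, the eigenvalues of $\gamma$ are algebraic over $k$, which forces $X_1 = X_2 = 0$. This map is therefore finite, and $\dim \Rps \geq 2$.
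\end{proof}

If $\chi : G_{F,S} \to \cO^\times$ is a continuous character lifting $\det \rhobar$, we write $\Rchi$ for the quotient of $\Rps$ over which the universal determinant restricts to $\chi$ on $G_{F,S}$.

\begin{theorem}\label{thm_fixed_det}
Suppose that $p \nmid n$ and that $\rhobar$ is not totally even. Then the three conclusions of Theorem \ref{thm_main} hold with $\Rchi$ in place of $\Rps$ and $e - 1 - r_2$ in place of $e$.
\end{theorem}

\begin{proof}
Let $\Delta$ be the maximal abelian pro-$p$ quotient of $\Gamma$, and let $\delta$ be the rank of $H^2(\Gamma, \Z_p)$. By the Euler characteristic formula, $\Delta$ has rank $s = 1 + r_2 + \delta$. By Theorem \ref{thm_profinite}(2), the conclusions of Proposition \ref{prop_model} hold for $\Rps$ with $e + \delta$ in place of $e$.

Since $p \nmid n$, every pseudodeformation is uniquely the twist of one with determinant $\chi$ by a residually trivial character. Thus $\Rps \cong \Rchi[[\Delta]]$. This ring is faithfully flat over $\Rchi$, and the inverse image in $\Spec \Rps$ of a non-empty closed subset of dimension $t$ has dimension $t + s$. Every minimal prime of $\Rchi$ lies below a minimal prime of $\Rps$, every cover by two proper closed subsets pulls back to such a cover, and the Gorenstein property descends along flat local maps. The three conclusions therefore hold for $\Rchi$ with the integer $e + \delta - s = e - 1 - r_2$.
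\end{proof}

In dimension 2 it follows that one can pass between any two components without meeting the reducible locus, as soon as $F$ has two infinite places.

\begin{corollary}
Suppose that $p$ is odd, that $n = 2$, and that $\chi(c) = -1$ for every complex conjugation $c$ at a real place. Let $X^{\mathrm{irr}} \subset \Spec \Rchi$ be the set of primes at which the universal determinant is absolutely irreducible. Then $X^{\mathrm{irr}}$ is dense. If $r_1 + r_2 \geq 2$, then it is connected.
\end{corollary}

\begin{proof}
We first show that $\dim \Rchi/\fp \leq 1 + [F:\Q]$ for $\fp \notin X^{\mathrm{irr}}$. The trace modulo $\fp$ factors through an abelian profinite quotient of $\Gamma$, which we may take to be virtually pro-$p$, by (D4). By class field theory, this quotient has an open pro-$p$ subgroup topologically generated by elements $\gamma_1, \dots, \gamma_t$ with $t \leq [F:\Q]$. Let $\fq$ be a prime containing $\fp$, $\varpi$ and the elements $\tr(\gamma_i) - 2$. The semisimple representation at $\fq$ is a sum of two characters, each trivial on the $\gamma_i$. By continuity the trace modulo $\fq$ factors through a finite group. Its values are then algebraic over $k$, and so lie in $k$ by Hensel's lemma. Since the traces topologically generate $\Rchi$, the prime $\fq$ is maximal. The bound follows from Krull's theorem.

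By Theorem \ref{thm_fixed_det}, every component has dimension at least $1 + 2r_1 + 3r_2 > 1 + [F:\Q]$, so $X^{\mathrm{irr}}$ contains every generic point. If $X^{\mathrm{irr}}$ were disconnected, then the closures of two complementary open and closed pieces would cover $\Spec \Rchi$ and meet only outside $X^{\mathrm{irr}}$. This would give $2r_1 + 3r_2 \leq 1 + [F:\Q]$, that is, $r_1 + r_2 \leq 1$.
\end{proof}

Theorem \ref{thm_profinite} is not specific to Galois groups. For a finitely presented group it shows that the usual count of generators and relations bounds every component of the character variety, including those that contain no irreducible character.

\begin{corollary}
Let $\Gamma_0$ be a group with a presentation having $g$ generators and $r \leq g - 2$ relators. Over any algebraically closed field, every irreducible component of the scheme of $n$-dimensional determinants of $\Gamma_0$ has dimension at least $1 + (g - r - 1)n^2$.
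\end{corollary}

\begin{proof}
Let $X$ be this scheme over $\Z$; it is of finite type, by (D3) and \cite{Ses77}. A closed point of $X$ comes from a direct sum $\rhobar$ of absolutely irreducible representations over some finite field $k$. Take $\cO = W(k)$, and let $\Gamma$ be the profinite completion of $\Gamma_0$. By (D4), the completed local ring of $X_\cO$ at $\rhobar$ is the ring $\Rps$ of $\Gamma$.

For a finite $k[\Gamma]$-module $M$, the map $H^i(\Gamma, M) \to H^i(\Gamma_0, M)$ is bijective for $i \leq 1$ and injective for $i = 2$. The presentation therefore gives $h^1 - h^0 - h^2 \geq (g-r-1) \dim M$, and Theorem \ref{thm_profinite}(1) applies with $q_{ij} = (g-r-1) n_i n_j$. By Proposition \ref{prop_model}, every component of $X$ has dimension at least $2 + (g-r-1)n^2$. Passing to a fibre over $\Spec \Z$ lowers this bound by at most 1.
\end{proof}

\end{document}
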